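\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\RR{{\mathbb R}}
\newcommand\NN{{\mathbb N}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fk{{\mathfrak k}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fb{{\mathfrak b}}
\newcommand\fc{{\mathfrak c}}
\newcommand\so{{\mathfrak{so}}}
\newcommand\gl{{\mathfrak{gl}}}
\newcommand\cS{{\mathcal S}}
\newcommand\cL{{\mathcal L}}
\newcommand\cE{{\mathcal E}}
\newcommand\cO{{\mathcal O}}
\newcommand\md{\ \operatorname{mod}\,}
\newcommand\proof{\noindent{\sl Proof. }}
\newcommand{\qed}{\hspace*{\fill}\hbox{$\Box$}\vspace{2ex}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{de}{Definition}[section]
\newtheorem{re}{Remark}[section]
\newtheorem{lm}{Lemma}[section]
\begin{document}
\title{Holonomy algebras and Diophantine equations}
\author{Claude}
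\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
To every polynomial $P$ with integer coefficients we attach an indecomposable nilpotent subalgebra of $\so(6,q)$. It is the holonomy algebra of a pseudo-Riemannian manifold if and only if $P$ has a real zero. It is the holonomy algebra of a geodesically complete manifold if and only if $P$ has a zero in non-negative integers, and then the metric can be chosen polynomial, Ricci-flat and symmetric of higher order. Consequently, in one fixed signature of index $6$ no algorithm recognises the holonomy algebras of complete manifolds or those of symmetric spaces of higher order. In contrast, we show that in every signature the holonomy algebras of real-analytic, possibly incomplete metrics form a computable semi-algebraic set.
\end{abstract}
\tableofcontents

\section{Introduction}

This paper deals with the question whether the holonomy algebras of pseudo-Riemannian manifolds of a given signature can be classified. A subalgebra $\fh\subset\so(p,q)$ is called the holonomy algebra of a connected manifold $(M,g)$ if some isometry $T_xM\to\RR^{p,q}$ carries the Lie algebra of the holonomy group onto $\fh$. The number $p$ is the index.

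We say that $\fh$ is indecomposable if it preserves no non-degenerate subspace other than $0$ and $\RR^{p,q}$. By the theorem of de Rham and Wu \cite{W67} it is enough to know the indecomposable holonomy algebras. The irreducible ones were determined by Berger and his successors, see \cite{Br00}. The remaining ones preserve an isotropic subspace, and they are the source of the difficulty.

Our starting point is the work of Kath and Olbrich on the case of parallel curvature. A symmetric space is encoded by a metric Lie algebra with an involution, whose fixed points form the holonomy algebra. In \cite{KO06} every metric Lie algebra without simple ideals is written canonically as ${\mathfrak l}^*\oplus{\mathfrak a}\oplus{\mathfrak l}$ with an isotropic ideal ${\mathfrak l}^*$. This gives a classification scheme in all signatures and explicit lists for small index. The same is done for symmetric spaces in \cite{KO09}, and the survey \cite{KO08} places this work within the open holonomy problem. One would like to carry out such a programme, index by index, without assuming $\nabla R=0$. A locally symmetric space is always locally isometric to a geodesically complete one. For general metrics this fails, so there are two problems, a local one and one for complete manifolds. The nearest generalisation of symmetric spaces is given by the symmetric spaces of higher order, i.e., the manifolds with $\nabla^kR=0$ for some $k$ (see \cite{BSS13} for Lorentzian signature and $k=2$).

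The local problem is solved in index $1$ \cite{BI93,L07,G06} and for special geometries such as Lorentz--K\"ahler manifolds \cite{G19}. Galaev \cite{G04} showed that every subalgebra of $\so(r,s)$ occurs as a part of a holonomy algebra in signature $(r+2,s+2)$. Thus the answer must be large for index at least $2$, but this does not rule out a description. For torsion-free affine connections it is known that some holonomy groups admit no complete realisation \cite{CMS96}.

We will see that the two problems behave very differently. For each $P\in\ZZ[n_1,\dots,n_m]$ we construct an indecomposable subalgebra $\fh_P\subset\so(6,q)$ such that
\begin{align}
\fh_P\text{ is a holonomy algebra}&\iff P\text{ has a zero in }\RR^m,\label{real}\\
\fh_P\text{ is the holonomy algebra of a complete manifold}&\iff P\text{ has a zero in }\NN_0^m\label{integer}
\end{align}
(Theorem \ref{main}). In (\ref{real}) the metric can be chosen real-analytic. In (\ref{integer}) it can be chosen polynomial and Ricci-flat, and ``complete manifold'' can be replaced by ``symmetric space of higher order''. Hilbert's tenth problem is unsolvable. Hence, already in a single signature $(6,q)$, no algorithm recognises the holonomy algebras of complete manifolds or those of symmetric spaces of higher order (Theorem \ref{summary}).

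The local problem for analytic metrics, on the other hand, has a solution in principle. In every signature these holonomy algebras form a semi-algebraic set, which can be computed (Theorem \ref{analytic}). By (\ref{real}) every semi-algebraic set defined over $\QQ$ occurs as a slice of such a set. Analyticity cannot be omitted here (Proposition \ref{smooth}).

The construction runs as follows. As in \cite{KO06} we work on a space $L^*\oplus E\oplus L$ with $L^*$ isotropic. Here $\dim L=6$ and $E$ is Euclidean. Through the first Bianchi identity each summand of $E$ imposes a linear condition on the curvature. Since $E$ is Euclidean, we can impose as many conditions as we like without raising the index. The second Bianchi identity turns them into linear differential equations with constant coefficients. The commutators in the holonomy algebra contribute one non-linear equation. In Section \ref{Sde} we show that this single equation suffices to express every system of algebraic ordinary differential equations. Section \ref{Siso} provides the metrics, which are a variant of the Riemann extensions of Patterson and Walker \cite{PW52}. In Section \ref{Slie} we combine the two and obtain a Lie algebra for every system of algebraic ordinary differential equations, whose realisations by metrics correspond to solutions of the system (Theorem \ref{univ}).

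The independent variable $\tau$ of the system becomes a function with parallel differential. On a complete manifold it therefore runs through all of $\RR$. Now $\tau z'=nz$ has non-zero local solutions for every real $n$, but a non-zero smooth solution on $\RR$ only for $n\in\NN_0$. This way of defining the integers is familiar from decision problems for differential equations \cite{S78,DL84}. What has to be proved is that the equation can be forced by prescribing nothing but the holonomy algebra.

\section{Differential equations}\label{Sde}

In this section we bring systems of algebraic ordinary differential equations into a form which can be read off from the Bianchi identities.

Manifolds are connected and maps are smooth. We write $\alpha\equiv0\md(\eta_1,\dots,\eta_k)$ if the components of a differential form $\alpha$ lie in the algebraic ideal generated by the $1$-forms $\eta_i$. If $\eta,\eta_1,\dots,\eta_k$ are pointwise independent, then $\alpha\wedge\eta\equiv0\md(\eta_1,\dots,\eta_k)$ is equivalent to $\alpha\equiv0\md(\eta,\eta_1,\dots,\eta_k)$. A construction is said to preserve regularity if it turns analytic data into analytic data and polynomial data into polynomial data. The letter $J$ denotes an open interval.

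\subsection{Definitions}

\begin{de}
An ordinary system $\cS$ consists of finitely many real polynomials $\Phi_i$ (the equations) and $\delta_0=1,\delta_1,\dots,\delta_k$ (the tests) in the variables $(\tau,\psi,\psi')\in\RR\times\RR^n\times\RR^n$. Let $\tau:M\to\RR$ be a submersion. A solution of $\cS$ on $(M,\tau)$ is a map $\psi:M\to\RR^n$ such that
\begin{itemize}
\item $d\psi=\psi'\,d\tau$ for a map $\psi':M\to\RR^n$,
\item $\Phi_i(\tau,\psi,\psi')=0$ for all $i$, and
\item the functions $\delta_j(\tau,\psi,\psi')$, $0\le j\le k$, are linearly independent over $\RR$.
\end{itemize}
For $M=J$ and $\tau={\rm id}$ we speak of a solution on $J$.
\end{de}

We use coordinates $x=(x_0,x_1,x_2)=(t,y_1,y_2)$ on $\RR^3$, with partial derivatives $\partial_0,\partial_1,\partial_2$. If $x:M\to\RR^3$ is a submersion, then a function $f$ on $M$ is called basic if $df\equiv0\md(dt,dy_1,dy_2)$. Locally it is a function of $x$, and the $\partial_if$ are again basic functions on $M$.

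\begin{de}
A linear system $\cL$ consists of finite-dimensional vector spaces $\fc,N,U,Z$, linear maps $\lambda_0,\lambda_1,\lambda_2:\fc\to N$ and $\pi:\fc\to U$, and a surjective linear map $\varepsilon:\fc\to Z$. A field is a triple $G=(G^0,G^1,G^2)$ of $\fc$-valued functions on an open subset of $\RR^3$ satisfying
$$\textstyle\sum_i\partial_iG^i=0,\qquad\sum_i\lambda_iG^i=0 .$$
\end{de}

We need two notions of a solution of $\cL$. The first will be extracted from a metric, and the second will be used to construct one.

\begin{de}\label{sol}
Let $(x,s):M\to\RR^3\times\RR$ be a submersion. A solution of $\cL$ on $M$ consists of basic functions $\gamma:M\to U$, $Q:M\to Z$, $u:M\to\RR$ and a function $\ell:M\to U$ with the following properties. Locally $(\gamma,Q)=(\pi G^0,\varepsilon G^2)\circ x$ for a field $G$, the values of $Q$ span $Z$, and
\begin{equation}\label{product}
\partial_1\partial_2\gamma=u\,\ell,\qquad d\ell\equiv0\md(dt,ds).
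\end{equation}
A standard solution of $\cL$ over $J$ consists of maps $\varphi:J\to U$, $\sigma:J\times\RR^2\to\RR$ and a field $G$ on $J\times\RR^2$ such that
$$\pi G^0=\sigma\,\varphi(t),\qquad \varepsilon G^0=\varepsilon G^1=0,$$
the values of $\varepsilon G^2$ span $Z$, and $\partial_1\partial_2\sigma$ is not identically zero.
\end{de}

\subsection{Reduction to linear systems}

\begin{lm}\label{first}
Let $\cE$ be a finite set of equations
\begin{equation}\label{hom}
\textstyle\sum_{|\alpha|=d}c_\alpha(\partial^\alpha f)=0,\qquad c_\alpha\in(U\oplus Z)^*,
\end{equation}
for a function $f=(\gamma,Q)$ with values in $U\oplus Z$. The order $d\ge1$ may depend on the equation. Assume that $\cE$ contains the equations $\partial_2Q=0$. Then there is a linear system with the following properties.
\begin{itemize}
\item[{\rm (a)}] For every field $G$ the pair $(\pi G^0,\varepsilon G^2)$ solves $\cE$.
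\item[{\rm (b)}] Every solution of $\cE$ on $J\times\RR^2$ arises in this way from a field on $J\times\RR^2$ with $\varepsilon G^0=\varepsilon G^1=0$. This construction preserves regularity.
\end{itemize}
Only the maps $\lambda_i$ depend on the $c_\alpha$, and they do so affinely.
\end{lm}
\proof
We first lower the order. For each equation (\ref{hom}) we introduce $(U\oplus Z)$-valued unknowns $f_\alpha$, $0<|\alpha|\le d$, and scalar unknowns $g_1,\dots,g_{d-1}$. We put $f_0=f$, $g_0=\sum_{|\alpha|=d}c_\alpha(f_\alpha)$, $g_d=0$ and replace (\ref{hom}) by
$$\partial_1f_{\alpha+e_i}=\partial_if_\alpha\quad(|\alpha|<d,\ i=0,1,2),\qquad \partial_2g_{j+1}=\partial_1g_j\quad(0\le j<d).$$
These equations imply $\partial_1^{|\alpha|}f_\alpha=\partial^\alpha f$ and $\partial_1^dg_0=\partial_2^dg_d=0$, hence (\ref{hom}). Conversely, let $f$ solve (\ref{hom}) on $J\times\RR^2$, and let $K_j$ denote integration with respect to $y_j$ from $0$. Then $f_\alpha=\partial^\alpha K_1^{|\alpha|}f$ and $g_j=\partial_1^jK_2^jg_0$ solve the new equations. Note that $g_d=K_2^d\partial_1^dg_0=0$.

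All scalar equations now have the form $\sum_i\partial_ih_i=0$, where the $h_i$ are linear combinations of the scalar unknowns. Let $\fc$ have one coordinate for each scalar unknown and one for each equation. Given a triple $G$, we read off the components of $Q$ from the corresponding coordinates of $G^2$, and all other unknowns from the corresponding coordinates of $G^0$. Let $\pi$ and $\varepsilon$ be the projections to the coordinates belonging to $\gamma$ and $Q$. For each equation and each $i$ we require that the coordinate of $G^i$ belonging to this equation equals $h_i$. These are linear conditions on $G$, which we write as $\sum\lambda_iG^i=0$. Then (a) holds. For (b) we assign to a component $h$ of $Q$ the triple $(0,0,h)$, to any other unknown $h$ the triple $(h,-K_1\partial_0h,0)$, and to an equation the triple $(h_0,h_1,h_2)$. All of them are free of divergence.
\qed

\begin{pr}\label{reduction}
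For every ordinary system $\cS$ there is a linear system $\cL$ with the following properties.
\begin{itemize}
\item[{\rm (a)}] A solution of $\cS$ on $J$ yields a standard solution of $\cL$ over $J$. This construction preserves regularity.
\item[{\rm (b)}] A solution of $\cL$ on $M$ yields a solution $\psi$ of $\cS$ on $(M,\tau)$, where $\tau=ct+c'$ with constants $c\ne0$ and $c'$. If $\gamma$ is a polynomial in $x$, then $\psi$ is a polynomial in $\tau$.
\end{itemize}
If the numbers of unknowns, equations and tests and a bound for the degrees are fixed, then only the maps $\lambda_i$ depend on the coefficients of $\cS$, and they do so affinely.
\end{pr}
\proof
Choose a bound $\ge1$ for the degrees. Let $\varphi_0=1$, $\varphi_1=\tau$, $\varphi_2,\dots,\varphi_r$ be all monomials in $(\tau,\psi,\psi')$ up to this degree. The $\Phi_i$ and $\delta_j$ become linear forms on $U=\RR^{r+1}$. For a function $\varphi$ with $\varphi_0=1$ the equations of $\cS$ are equivalent to equations of the form
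\begin{equation}\label{normal}
\textstyle\sum_{i,j}q_{ij}\varphi_i\varphi_j=0\quad(q\in\Sigma),\qquad\quad \varphi_i'=\varphi_j\quad((i,j)\in\Delta).
\end{equation}
Here $\Sigma$ consists of the quadratic forms $\varphi_0\Phi_i(\varphi)$ and of all relations $\varphi_0\varphi_h-\varphi_i\varphi_j$ between the monomials. The set $\Delta$ consists of $(1,0)$ and the pairs of indices belonging to $(\psi_i,\psi_i')$.

Put $d=r+1$, $l=d+3$, $Z=\RR^{l+k+1}$ and
$$\Pi=\partial_1\partial_2\gamma,\qquad D_i=\partial_1^i\partial_2^{d-i}\quad(0\le i\le r),\qquad D_*=\partial_1^{d+1}.$$
Let $\cE$ consist of the equations
\begin{align}
&\partial_iD_0\Pi_0=\partial_iD_*\Pi_0=0\quad(i=0,1,2),\label{E1}\\
&D_i\Pi_0=D_0\Pi_i\quad(0\le i\le r),\qquad \textstyle\sum_{i,j}q_{ij}D_i\Pi_j=0\quad(q\in\Sigma),\label{E2}\\
&\partial_0D_0\Pi_i=D_*\Pi_j\quad((i,j)\in\Delta),\label{E3}\\
&\partial_1Q=\partial_2Q=0,\quad\partial_0^lQ_i=0\ \ (1\le i\le l),\quad\partial_0^lQ_{l+1+j}=D_*\delta_j(\Pi)\ \ (0\le j\le k).\label{E4}
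\end{align}
Each of them has the form (\ref{hom}). Let $\cL$ be the linear system given by Lemma \ref{first}.

(a) Let $\varphi(t)$ be the vector of monomials of a solution on $J$. We set
$$u=\sum_{i=0}^r\varphi_i(t)\,\frac{y_1^i\,y_2^{d-i}}{i!\,(d-i)!}+\frac{y_1^{d+1}}{(d+1)!},\qquad\sigma=K_1K_2u,\qquad\gamma=\sigma\varphi .$$
Then $\Pi=u\varphi$, $D_iu=\varphi_i$ and $D_*u=1$. Thus (\ref{E1}) -- (\ref{E3}) follow from (\ref{normal}). Let $Q_i=t^{i-1}$ for $i\le l$, and let $Q_{l+1+j}$ be an $l$-fold primitive of $\delta_j(\varphi(t))$. Then (\ref{E4}) holds, and the components of $Q$ are linearly independent because the tests are. Now apply Lemma \ref{first}\,(b).

(b) By Lemma \ref{first}\,(a) the equations $\cE$ hold on $M$. The functions $D_*\delta_j(\Pi)$ are linearly independent. Otherwise $Q_1,\dots,Q_l$ and a non-trivial combination of the remaining components of $Q$ would be $l+1$ linearly independent polynomials in $t$ of degree less than $l$.

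By (\ref{E1}) the functions $w=D_0\Pi_0$ and $w_*=D_*\Pi_0=D_*\delta_0(\Pi)$ are constant, and we have just seen that $w_*\ne0$. Equation (\ref{product}) gives $D_*\Pi=(D_*u)\,\ell$. Hence $\ell_0$ vanishes nowhere, and
$$\varphi:=\ell/\ell_0=D_*\Pi/w_*$$
satisfies $\Pi=\Pi_0\varphi$. The function $\varphi$ is basic and $d\varphi\equiv0\md(dt,ds)$, so $d\varphi$ is a multiple of $dt$. Now (\ref{E3}) reads $w\,\partial_0\varphi_i=w_*\varphi_j$. For $(i,j)=(1,0)$ this shows that $w\ne0$ and $\varphi_1=ct+c'$ with $c=w_*/w$. Finally, (\ref{E2}) gives $D_i\Pi_0=w\varphi_i$ and $w\sum q_{ij}\varphi_i\varphi_j=0$. Thus $\varphi$ solves (\ref{normal}) with respect to $\tau=\varphi_1$, and the tests $\delta_j(\varphi)=D_*\delta_j(\Pi)/w_*$ are independent. If $\gamma$ is a polynomial, then so is $\varphi$.
\qed

\section{Isotropic extensions}\label{Siso}

Here we extend certain nilpotent linear Lie algebras $\fk$ to orthogonal Lie algebras $\hat\fk$. We then relate metrics with holonomy algebra $\hat\fk$ to a structure equation which involves only $\fk$.

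\subsection{Definition}

Let $L=L_0\oplus L_1$ be a vector space of dimension at least $3$, and let $E$ be a Euclidean space. We equip $T=L^*\oplus E\oplus L$ with the inner product given by
$$\langle v+e+z,\,v+e+z\rangle=2v(z)+|e|^2 .$$
Its index is $\dim L$. We identify $V:=T/L^*$ with $E\oplus L$.

\begin{de}
A subalgebra $\fk\subset\gl(V)$ is called triangular if
\begin{itemize}
\item $\fk L_0\subset L_1\oplus E$, $\ \fk L_1\subset E$ and $\fk E=0$,
\item $E\subset\fk V$, and $\fk$ contains ${\rm Hom}(L,\RR e_0)$ for some unit vector $e_0\in E$.
\end{itemize}
Its isotropic extension $\hat\fk$ consists of all elements of $\so(T)$ which preserve $L^*$ and induce an element of $\fk$ on $V$.
\end{de}

An element of $\fk$ with components $A_L:L\to L$ and $A_E:L\to E$ is induced by the skew-symmetric map $z\mapsto A_Lz+A_Ez$, $e\mapsto-A_E^*e$, $v\mapsto-A_L^*v$. Thus we have an exact sequence
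\begin{equation}\label{exact}
0\longrightarrow\textstyle\bigwedge^2L^*\longrightarrow\hat\fk\longrightarrow\fk\longrightarrow0 .
\end{equation}

\begin{lm}\label{hat}
Let $\fk$ be triangular. Then $\hat\fk$ consists of nilpotent endomorphisms, it is indecomposable, and $\bigwedge^2L^*\subset[\hat\fk,\hat\fk]$.
\end{lm}
\proof
The algebra $\hat\fk$ maps each member of the flag
$$T\supset L^*+E+L_1\supset L^*+E\supset L^*\supset L_0^*\supset0$$
into the next one. It contains $e_0\wedge\xi$ for all $\xi\in L^*$, and $[e_0\wedge\xi,e_0\wedge\xi']=\pm\,\xi\wedge\xi'$.

Let $T=T'\oplus T''$ be an invariant orthogonal decomposition. If a vector $X$ does not lie in $(L^*)^\perp=L^*+E$, then $(\bigwedge^2L^*)X$ is a hyperplane of $L^*$. Two hyperplanes of $L^*$ intersect non-trivially. Hence we may assume $T''\subset L^*+E$, i.e., $L^*\subset T'$. Then $\hat\fk T''\subset L^*\cap T''=0$, so $\hat\fk T\subset T'$. Because of $E\subset\fk V$ we obtain $L^*+E\subset T'$, thus $T''=0$.
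\qed

A character of a Lie algebra is a linear form which vanishes on all commutators.

\begin{de}
A $\fk$-structure on a manifold $M$ consists of a pointwise surjective $V$-valued $1$-form $\theta$ and a $\fk$-valued $1$-form $\Theta$ such that
\begin{equation}\label{structure}
d\theta+\Theta\wedge\theta=0 .
\end{equation}
It is called full if for every non-zero character $\chi$ of $\fk$ the form $d\chi(\Theta)$ is not identically zero.
\end{de}

\begin{lm}\label{frame}
Let $\fk$ be triangular, and let $M$ be a simply connected pseudo-Riemannian manifold with holonomy algebra $\hat\fk\subset\so(T\oplus T_0)$, where $\hat\fk$ acts trivially on the non-degenerate space $T_0$. Then $M$ has a full $\fk$-structure such that the $L_0$-component of $\theta$ is parallel. If $\nabla^kR=0$, then $\nabla^k\,d\chi(\Theta)=0$ for all characters $\chi$ of $\fk$.
\end{lm}
\proof
The holonomy group is the unipotent group $\exp\hat\fk$. It is contractible, so the holonomy bundle has a global section. We pull back the canonical form and the Levi-Civita connection form by this section and project them to $V$ and $\fk$. This gives a $\fk$-structure. The projection to $L_0$ is invariant under the holonomy group, so the $L_0$-component of $\theta$ is parallel.

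A character $\chi$ of $\fk$ is also a character of $\hat\fk$. It defines a parallel linear form on the bundle of holonomy algebras, and $d\chi(\Theta)=\chi\circ R$. This proves the last assertion. Fullness follows from the Ambrose--Singer theorem.
\qed

\subsection{The standard model}

Let $\cO\subset L_0$ be open and convex, and let $M=\cO\times L_1\times E$. We denote the points of $M$ by $(z_0,z_1,e)$ and put $z=(z_0,z_1)$. A $\fk$-structure on $M$ is called standard if
$$\theta=(dz_0,\ dz_1+b_1,\ de+b_2),$$
where $b_1$ and the ${\rm Hom}(L_0,L_1)$-component of $\Theta$ are pulled back from $\cO$, while $b_2$ and the other components of $\Theta$ are pulled back from $\cO\times L_1$.

\begin{pr}\label{model}
Let $\fk$ be triangular. A full standard $\fk$-structure on $M$ determines a Ricci-flat metric $g$ on $M\times L^*$ with holonomy algebra $\hat\fk$. This construction preserves regularity. If $\cO=L_0$, then $g$ is geodesically complete. If the structure is polynomial, then $\nabla^kR=0$ for some $k$.
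\end{pr}
\proof
The coframe $\theta$ and the connection form $\Theta$ define a torsion-free connection $\nabla^0$ on $M$. Its geodesics $c$ satisfy $\frac{d}{dr}\theta(\dot c)+\Theta(\dot c)\theta(\dot c)=0$. Solving successively for the second derivatives we get
\begin{equation}\label{geo}
\ddot z_0=0,\qquad\ddot z_1=-\Gamma^1_{z_0}(\dot z_0,\dot z_0),\qquad\ddot e=-\Gamma^2_z(\dot z,\dot z),
\end{equation}
where $\Gamma^1$ is an $L_1$-valued symmetric $2$-tensor on $\cO$ and $\Gamma^2$ is an $E$-valued one on $\cO\times L_1$. With $v=(v_0,v_1)\in L_0^*\oplus L_1^*$ we put
$$g=2\,dv(dz)+|de|^2-2\,v_1(\Gamma^1)-2\,\langle e,\Gamma^2\rangle .$$
The Euler--Lagrange equations for $v$ and $e$ are exactly (\ref{geo}). Those for $z_1$ express $\ddot v_1$ in terms of $z,e$ and their velocities. Those for $z_0$ express $\ddot v_0$ in terms of $z,e,v_1$ and their velocities. We arrange the coordinates in the five groups $z_0,z_1,e,v_1,v_0$, in this order. Then the Christoffel symbols of $g$ have the following property:
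\begin{itemize}
\item[$(*)$] $\Gamma^a_{bc}$ vanishes unless $b$ and $c$ belong to groups preceding that of $a$, and it depends only on the coordinates in these preceding groups.
\end{itemize}
By $(*)$ every term in
$${\rm Ric}_{bc}=\partial_a\Gamma^a_{bc}-\partial_c\Gamma^a_{ab}+\Gamma^a_{ad}\Gamma^d_{bc}-\Gamma^a_{cd}\Gamma^d_{ab}$$
vanishes. Moreover, the geodesic equations are solved by successive integrations, so $g$ is complete if $\cO=L_0$.

In the polynomial case $(*)$ allows us to give the coordinates positive integer weights $w_a$ such that each non-zero $\Gamma^a_{bc}$ has weighted degree at most $w_a-w_b-w_c$. Say that a covariant tensor $S$ has weight at most $C$ if $\deg S_{b_1\dots b_j}+w_{b_1}+\dots+w_{b_j}\le C$ for all its non-zero components. Then $\nabla S$ has weight at most $C$, too. The covariant curvature tensor is polynomial, so it has weight at most $C$ for some $C$. Hence $\nabla^kR=0$ for $k>C$.

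It remains to determine the holonomy algebra. That of $\nabla^0$ is a subalgebra of $\fk$. If it were a proper one, then a non-zero character $\chi$ of $\fk$ would vanish on it, since $\fk$ is nilpotent. This would give $d\chi(\Theta)=0$, which is excluded. So $\nabla^0$ has holonomy algebra $\fk$.

By (\ref{geo}) the projection $M\times L^*\to M$ is an affine map. Its kernel is therefore a parallel isotropic distribution, and the connection on the quotient bundle is the pull-back of $\nabla^0$. The orthogonal space of this distribution is tangent to $E\times L^*$, and $\theta$ restricts to $de$ on it. Thus we can identify a tangent space isometrically with $T$ in such a way that $\theta$ becomes the projection $T\to V$. Then the holonomy algebra of $g$ is a subalgebra of $\hat\fk$ which projects onto $\fk$. By Lemma \ref{hat} it projects onto $\hat\fk/[\hat\fk,\hat\fk]$. Since $\hat\fk$ is nilpotent, it equals $\hat\fk$.
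\qed

\section{The Lie algebra of a differential equation}\label{Slie}

We now associate a triangular Lie algebra $\fk$ with a linear system $\cL$ and compare full $\fk$-structures with solutions of $\cL$.

\subsection{Definition}

Let $L_0=\RR^4$ with coordinates $t,y_1,y_2,s$, and let $L_1=\RR^2$ with basis $k_1,k_2$ and coordinates $\kappa_1,\kappa_2$. For a vector $n$ and $\xi\in L^*$ we write $n\otimes\xi$ for the map $z\mapsto\xi(z)n$. Put $\fb=\fc\oplus U\oplus U\oplus U$, with elements $X=(X_0,X_1,X_2,X_3)$. Each row $\nu$ of the following table defines a vector space $N_\nu$, a linear map $\rho_\nu:\fb\to{\rm Hom}(L,N_\nu)$ and a subspace $I_\nu\subset L^*$. The rows with subscript $j$ occur twice, for $j=1,2$.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|l|l|}
\hline
$\nu$&$N_\nu$&$\rho_\nu(X)$&$I_\nu$ is spanned by\\
\hline\hline
$1$&$\fb$&$X\otimes s$&$t,\ y_1,\ y_2$\\
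$2$&$N$&$\lambda_0X_0\otimes t+\lambda_1X_0\otimes y_1+\lambda_2X_0\otimes y_2$&$s$\\
$3$&$Z$&$\varepsilon X_0\otimes t$&$0$\\
$4$&$Z$&$\varepsilon X_0\otimes y_1$&$0$\\
$5_j$&$U$&$\pi X_0\otimes y_j$&$t$\\
$6$&$U$&$X_3\otimes y_1$&$t$\\
$7$&$U$&$X_3\otimes y_2+\pi X_0\otimes s$&$t$\\
$8_j$&$U$&$X_j\otimes s$&$t$\\
$9_j$&$U$&$X_j\otimes\kappa_j$&$t,\ y_j$\\
$10$&$U$&$(X_1+X_2-X_3)\otimes(\kappa_1+\kappa_2)$&$t,\ y_1+y_2$\\
$11$&$\RR$&$0$&all of $L^*$\\
\hline
\end{tabular}
\end{center}
Let $E=\bigoplus_\nu N_\nu$, made Euclidean by a choice of bases, and let $\rho=\sum_\nu\rho_\nu$. We extend maps defined on $L$ by zero on $E$ and set
$$Y=k_1\otimes y_1+k_2\otimes y_2,\qquad\fm=(L_1\otimes t)\oplus\bigoplus_\nu N_\nu\otimes I_\nu,\qquad\fk=\RR Y\oplus\rho(\fb)\oplus\fm .$$
The last sum is direct because of row $1$.

\begin{lm}
The space $\fk$ is a triangular Lie algebra, and $[\fk,\fk]\subset\fm$.
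\end{lm}
\proof
For $A\in\fk$ we have $\xi\circ A=0$ if $\xi\in L_0^*$. Furthermore, $\kappa_j\circ A$ lies in the span of $t,y_j$, and $(\kappa_1+\kappa_2)\circ A$ lies in the span of $t,y_1+y_2$. The table now shows that the product of any two elements of $\fk$ belongs to $\bigoplus N_\nu\otimes I_\nu$. The space $\fm V$ contains $N_\nu$ for $\nu\ne3,4$. Since $\varepsilon$ is surjective, $\fk V$ also contains $N_3$ and $N_4$. Row $11$ provides the vector $e_0$.
\qed

Consider a pointwise surjective $V$-valued $1$-form $\theta$ whose $L_0$-component is exact. We write this component as $(dt,dy_1,dy_2,ds)$. Let $\omega_j=\kappa_j\circ\theta$, and let $\theta_\nu$ be the $N_\nu$-component of $\theta$. A congruence modulo $I_\nu$ means a congruence modulo the forms $\xi\circ\theta$, $\xi\in I_\nu$. Let $A$ be a real and $B$ a $\fb$-valued $1$-form. There is an $\fm$-valued $1$-form $\mu$ such that
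$$\Theta=A\,Y+\rho(B)+\mu$$
satisfies (\ref{structure}) if and only if
\begin{align}
d\omega_j+A\wedge dy_j&\equiv0\md dt\qquad(j=1,2),\label{S1}\\
d\theta_\nu+\rho_\nu(B)\wedge\theta&\equiv0\md I_\nu\qquad\text{for all }\nu.\label{S2}
\end{align}
Assume (\ref{S1}) and put $F=dB=(F_0,F_1,F_2,F_3)$. For every linear form $\xi$ displayed in $\rho_\nu$ we have $d(\xi\circ\theta)\equiv0\md I_\nu$. Hence $\rho_\nu(B)\wedge\theta$ is closed modulo $I_\nu$ if and only if
\begin{equation}\label{Bianchi}
\rho_\nu(F)\wedge\theta\equiv0\md I_\nu .
\end{equation}
For $\nu\neq11$ the ideal in question is generated by exact forms, and for $\nu=11$ condition (\ref{Bianchi}) is empty. Thus (\ref{S2}) implies (\ref{Bianchi}).

\subsection{From structures to solutions}

\begin{pr}\label{nec}
A full $\fk$-structure on a simply connected manifold $M$ yields a solution of $\cL$ on $M$. The differential of the submersion $(x,s)$ is the $L_0$-component of $\theta$, and
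\begin{equation}\label{gamma}
\pi F_0\wedge dt=\gamma\,dt\wedge dy_1\wedge dy_2 .
\end{equation}
\end{pr}
\proof
The $L_0$-component of $\theta$ is closed by (\ref{structure}), hence exact. We evaluate (\ref{Bianchi}) row by row. Rows $3$, $4$ and $5_j$ and the differential of (\ref{S1}) show that there are functions $Q,\gamma,u$ with
$$\varepsilon F_0=Q\,dt\wedge dy_1,\qquad\pi F_0\equiv\gamma\,dy_1\wedge dy_2\md dt,\qquad dA\equiv u\,dy_1\wedge dy_2\md dt .$$
The left hand sides are closed, so $Q,\gamma,u$ are basic. For $0\ne\eta\in Z^*$ the map $aY+\rho(X)+m\mapsto\eta(\varepsilon X_0)$ is a non-zero character of $\fk$. By fullness $\eta(Q)$ is not identically zero. Hence the values of $Q$ span $Z$.

Through any point of $M$ there is a local section of $x$ on which $s$ is constant. We write the pull-back of $F_0$ by this section as
\begin{equation}\label{star}
G^0\,dy_1\wedge dy_2+G^1\,dy_2\wedge dt+G^2\,dt\wedge dy_1 .
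\end{equation}
This form is closed, and row $2$ says that $\sum\lambda_iG^i=0$. So $G$ is a field with $\pi G^0=\gamma$ and $\varepsilon G^2=Q$.

It remains to prove (\ref{product}). By row $6$ we have $F_3\equiv dy_1\wedge\alpha\md dt$ for a $1$-form $\alpha$. Row $7$ gives $\alpha\equiv\gamma\,ds\md(dt,dy_1,dy_2)$. Therefore
$$F_3\equiv\gamma\,dy_1\wedge ds\md(dt,dy_1+dy_2).$$
By rows $8_j$ and $9_j$ there are $U$-valued functions $\ell^j,m^j$ such that
$$F_j\equiv\beta_j\wedge ds\md dt,\qquad\beta_j=\ell^j\omega_j+m^jdy_j\qquad(j=1,2).$$
Row $10$ now reads
$$\big((\ell^1-\ell^2)\,\omega_1+(m^1-m^2-\gamma)\,dy_1\big)\wedge ds\equiv0\md(dt,\,dy_1+dy_2,\,\omega_1+\omega_2).$$
Thus $\ell^1=\ell^2=:\ell$ and $m^1-m^2=\gamma$.

We restrict all forms to a level set of $(t,s)$. There $\beta_j$ is closed, because $F_j$ is closed on $M$. By (\ref{S1}) this means
$$d\ell\wedge\omega_j+(dm^j-\ell A)\wedge dy_j=0\qquad(j=1,2).$$
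Hence $d\ell$ is a combination of $\omega_1,dy_1$ and also of $\omega_2,dy_2$, so $d\ell=0$ on the level set. It follows that $dm^j-\ell A=p^jdy_j$ for certain functions $p^j$. Subtracting these two equations we find $p^1=\partial_1\gamma$. We differentiate $\ell A=dm^1-\partial_1\gamma\,dy_1$ and obtain $u\,\ell=\partial_1\partial_2\gamma$.
\qed

\subsection{From solutions to structures}

\begin{pr}\label{suf}
A standard solution of $\cL$ over $J$ yields a full standard $\fk$-structure with $\cO=J\times\RR^3$. This construction preserves regularity.
\end{pr}
\proof
Let $(\varphi,\sigma,G)$ be a standard solution. We put
$$A=-\partial_1\sigma\,dy_1,\qquad\omega_1=d\kappa_1,\qquad\omega_2=d\kappa_2+\sigma\,dy_2 .$$
Then (\ref{S1}) holds. Let $B_0$ be the radial primitive of the closed form (\ref{star}) on $J\times\RR^2$ with respect to some base point, and let
$$B_j=\kappa_j\,\varphi(t)\,ds\quad(j=1,2),\qquad B_3=-s\,\gamma\,dy_1,\qquad\text{where }\gamma=\sigma\varphi .$$
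Thus $F_j=d(\kappa_j\varphi)\wedge ds$ for $j=1,2$ and $F_3=dy_1\wedge(\gamma\,ds+s\,d\gamma)$.

We check (\ref{Bianchi}). Rows $2$, $3$ and $4$ hold by the conditions on $G$. Rows $1$, $5_j$, $6$, $8_j$ and $9_j$ are immediate. Row $7$ holds because, modulo $dt$, we have $F_3\wedge dy_2\equiv-\gamma\,dy_1\wedge dy_2\wedge ds\equiv-\pi F_0\wedge ds$. For row $10$ we compute modulo $(dt,dy_1+dy_2,\omega_1+\omega_2)$. Then $d\kappa_1+d\kappa_2\equiv\sigma\,dy_1$, so $F_1+F_2\equiv\gamma\,dy_1\wedge ds\equiv F_3$.

To achieve fullness we will modify the data twice. Both times we use the following observation. Given a finite-dimensional space $W$ of forms and finitely many infinite-dimensional spaces of forms, one can choose an element of each of the latter such that the chosen forms are linearly independent modulo $W$.

Let $X^1,X^2,\dots$ be a basis of $\fb'=\{X\in\fb\mid\varepsilon X_0=0\}$. We choose polynomials $a_i(t)$ such that the forms $da_i\wedge ds$ are independent modulo the span of the components of $dA$ and $dB$. Then we replace $B$ by $B+\sum a_iX^i\,ds$. This does not affect (\ref{Bianchi}), since $I_\nu$ contains $t$ or $s$ for $\nu\ne3,4$, while $\rho_3$ and $\rho_4$ vanish on $\fb'$.

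Let $\nu\ne11$. The $2$-form $\rho_\nu(B)\wedge\theta$ involves only the $L$-component of $\theta$, which is already defined. It is a form on $J\times\RR^5$ and it is closed modulo $I_\nu$. After a linear change of $(y_1,y_2)$ the space $I_\nu$ is spanned by coordinates. The Poincar\'e lemma with these coordinates as parameters gives a $1$-form $\alpha_\nu$ on $J\times\RR^5$ with $d\alpha_\nu+\rho_\nu(B)\wedge\theta\equiv0\md I_\nu$. The radial homotopy formula for $\alpha_\nu$ preserves regularity. We put $\alpha_{11}=0$ and $\theta_\nu=de_\nu+\alpha_\nu$, where $e_\nu$ is the $N_\nu$-component of $e$. Now (\ref{S1}) and (\ref{S2}) hold. Reading off $\mu$ from the coefficients of their left hand sides we obtain a standard $\fk$-structure $(\theta,\Theta^0)$.

The space $\fm$ has a basis of elements $m_i=n_i\otimes\xi_i$. For polynomials $f_i$ on $L_0$ we set
$$\Theta=\Theta^0+\textstyle\sum_if_i\,(\xi_i\circ\theta)\,m_i .$$
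The additional term does not contribute to $\Theta\wedge\theta$, so $(\theta,\Theta)$ is again a standard $\fk$-structure. For each $i$ the forms $d(f\cdot\xi_i\circ\theta)$, with $f$ a polynomial on $L_0$, fill an infinite-dimensional space. We choose the $f_i$ such that the forms $d(f_i\cdot\xi_i\circ\theta)$ are independent modulo the span of the components of $d\Theta^0$.

Let $\chi$ be a character with $d\chi(\Theta)=0$. It vanishes on $\fm$ by the choice of the $f_i$, and then on $\rho(\fb')$ by the choice of the $a_i$. Hence $\chi(\rho(X))=\eta(\varepsilon X_0)$ for some $\eta\in Z^*$, and
$$0=\chi(Y)\,dA+\eta(\varepsilon G^2)\,dt\wedge dy_1 .$$
Since $dA\equiv\partial_1\partial_2\sigma\,dy_1\wedge dy_2\md dt$, we get $\chi(Y)=0$. The values of $\varepsilon G^2$ span $Z$, so $\eta=0$. Thus $\chi=0$, and the structure is full.
\qed

The results obtained so far combine to the following theorem.

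\begin{theo}\label{univ}
For every ordinary system $\cS$ there is an indecomposable subalgebra $\fh(\cS)\subset\so(6,q)$ of nilpotent matrices with the following properties.
\begin{itemize}
\item[{\rm (a)}] If $\cS$ has a solution on $J$, then $\fh(\cS)$ is the holonomy algebra of a Ricci-flat metric on $J\times\RR^{q+5}$. This metric is analytic if the solution is analytic, and it is complete if $J=\RR$. If the solution is polynomial, then the metric is polynomial and $\nabla^kR=0$ for some $k$.
\item[{\rm (b)}] Let $M$ be simply connected with holonomy algebra $\fh(\cS)$, possibly acting trivially on an additional non-degenerate summand. Then there are a function $\tau$ with non-zero parallel differential and a solution $\psi$ of $\cS$ on $(M,\tau)$. If $\nabla^kR=0$ for some $k$, then $\psi$ is a polynomial in $\tau$.
\item[{\rm (c)}] Fix the numbers of unknowns, equations and tests and a bound for the degrees. Then $q$ is fixed, and one can compute a basis of $\fh(\cS)$ whose matrix entries are affine functions over $\QQ$ of the coefficients of $\cS$.
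\end{itemize}
\end{theo}
\proof
Let $\cL$ be the linear system of Proposition \ref{reduction}, let $\fk$ be its Lie algebra, and put $\fh(\cS)=\hat\fk$. By Lemma \ref{hat} it is indecomposable and consists of nilpotent matrices. Assertion (a) follows from Propositions \ref{reduction}\,(a), \ref{suf} and \ref{model}. The first part of (b) follows from Lemma \ref{frame} and Propositions \ref{nec} and \ref{reduction}\,(b).

Suppose that $\nabla^kR=0$. The components of $\pi F_0$ have the form $d\chi(\Theta)$, so they are annihilated by $\nabla^k$. The forms $dx_i$ are parallel. Hence (\ref{gamma}) gives $\nabla^k\gamma=0$, i.e., all partial derivatives of $\gamma$ of order $k$ vanish. Thus $\gamma$ is a polynomial in $x$, and $\psi$ is a polynomial in $\tau$.

All constructions are explicit and defined over $\QQ$, and the coefficients of $\cS$ enter only in row $2$ of the table. A basis of $\hat\fk$ is obtained from (\ref{exact}) and the lift described there. Since $T$ is isometric to $\RR^{6,q}$ over $\QQ$, this proves (c).
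\qed

\section{Holonomy algebras of analytic metrics}\label{San}

Before we apply Theorem \ref{univ} we show that the local problem for analytic metrics can be solved by an algorithm. This section is independent of the preceding ones. It combines the elimination theories of Thomas and Tarski. For ordinary differential equations the corresponding decidability result is due to Singer \cite{S78}.

A differential system consists of finitely many equations $\Phi=0$ and inequations $\Psi\ne0$, where $\Phi$ and $\Psi$ are polynomials over $\QQ$ in some unknown functions and their partial derivatives. An analytic map on a connected open set solves it if every $\Phi$ vanishes identically and no $\Psi$ does. We use the Thomas decomposition with respect to an orderly Riquier ranking, together with Riquier's existence theorem (see \cite{BGLR12}, \cite[Section 2.2]{Ro14} and \cite{Ri10}). They give the following.

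{\it From a differential system $\Sigma$ one can compute finitely many differential systems $\Sigma_i$, called simple, and a bound $o$ for their orders such that:
\begin{itemize}
\item[{\rm (T1)}] An analytic map solves $\Sigma$ if and only if it solves one of the $\Sigma_i$.
\item[{\rm (T2)}] Suppose that an $o$-jet satisfies the inequations of $\Sigma_i$, its equations, and all derivatives of its equations which have order at most $o$. Then it is the jet of a convergent power series solution of $\Sigma_i$.
\end{itemize}}
\noindent
In (T2) one may set all parametric derivatives of order greater than $o$ equal to zero. The other Taylor coefficients are then rational functions over $\QQ$ of the given jet. Hence a real jet extends to a real solution.

\begin{theo}\label{analytic}
Let $H\subset\so(p,q)^d$ be the set of all tuples which form a basis of the holonomy algebra of a real-analytic pseudo-Riemannian manifold. Then $H$ is a semi-algebraic set defined over $\QQ$, and a defining formula can be computed from $(p,q,d)$.
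\end{theo}
\proof
On open subsets of $\RR^{p+q}$ we consider unknown $\so(p,q)$-valued functions $X_1,\dots,X_d$, an unknown $\RR^{p,q}$-valued $1$-form $\theta$ and unknown real $1$-forms $\Theta^1,\dots,\Theta^d$, subject to
\begin{equation}\label{sys}
dX_a=0,\qquad d\theta+\textstyle\sum_a\Theta^a\wedge X_a\theta=0,\qquad\det\theta\ne0 .
\end{equation}
Let $X=(X_a)$ be a basis of a subalgebra $\fh$. This is a semi-algebraic condition. Where $\det\theta$ does not vanish, a real solution defines a metric $\langle\theta,\theta\rangle$ with holonomy algebra contained in $\fh$. Conversely, every analytic metric with holonomy algebra $\fh$ is locally of this form, as one sees by using a radially parallel frame.

Let $\fh_j\subset\fh$ be the span of the values of $R,\nabla R,\dots,\nabla^jR$ at a given point, taken in the frame $\theta$. For an analytic metric the union of the $\fh_j$ is the holonomy algebra \cite[Chapters II.10 and III.9]{KN63}. The dimensions of $\fh_0,\dots,\fh_{d+1}$ are constant on a dense open set. There $\fh_j=\fh_{j+1}$ for some $j\le d$. Then $\fh_j$ is a parallel subbundle, and the sequence is stationary from $j$ on.

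Thus the holonomy algebra equals $\fh$ if and only if $\dim\fh_d=d$ somewhere. This says that the sum of the squares of certain $d\times d$ minors is not identically zero. After multiplication by a power of $\det\theta$ it is a polynomial inequation in the unknowns and their derivatives. We add it to (\ref{sys}) and call the result $\Sigma$. A basis $X$ of a subalgebra belongs to $H$ if and only if it is the constant value of $(X_a)$ in some real-analytic solution of $\Sigma$.

Let $Z_i$ be the semi-algebraic set of real $o$-jets satisfying the conditions in (T2). By (T1) the jet of a real-analytic solution of $\Sigma$ at a generic point lies in some $Z_i$. By (T2) every point of $Z_i$ comes from such a solution. Hence $H$ consists of those bases of subalgebras which lie in the projection of $\bigcup Z_i$ to the variables $X_a$. The assertion follows from Tarski's quantifier elimination \cite{T51}.
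\qed

\begin{re}\label{fixedk}
{\rm The proof remains valid if we add ${\rm Ric}=0$, or $\nabla^kR=0$ for a fixed $k$, to the system $\Sigma$.}
\end{re}

\section{Holonomy algebras of index 6}\label{Ssix}

By a polynomial family we mean a family of subalgebras $\fh_a\subset\so(p,q)$, $a\in\RR^r$, given by matrices with entries in $\QQ[a]$ which form a basis of $\fh_a$ for every $a$.

\subsection{Complete metrics}

\begin{theo}\label{main}
From a polynomial $P\in\ZZ[a_1,\dots,a_r,n_1,\dots,n_m]$ one can compute a number $q$ and a polynomial family of indecomposable nilpotent subalgebras $\fh_a\subset\so(6,q)$ such that the following holds for all $a\in\RR^r$.
\begin{itemize}
\item[{\rm (A)}] The following conditions are equivalent:
\begin{itemize}
\item[{\rm (i)}] $P(a,\cdot)$ has a zero in $\RR^m$;
\item[{\rm (ii)}] $\fh_a$ is the holonomy algebra of a pseudo-Riemannian manifold;
\item[{\rm (iii)}] $\fh_a$ is the holonomy algebra of an analytic Ricci-flat manifold.
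\end{itemize}
\item[{\rm (B)}] The following conditions are equivalent:
\begin{itemize}
\item[{\rm (i)}] $P(a,\cdot)$ has a zero in $\NN_0^m$;
\item[{\rm (ii)}] $\fh_a$ is the holonomy algebra of a geodesically complete manifold;
\item[{\rm (iii)}] $\fh_a$ is the holonomy algebra of a manifold with $\nabla^kR=0$ for some $k$;
\item[{\rm (iv)}] $\fh_a$ is the holonomy algebra of a geodesically complete Ricci-flat polynomial metric on $\RR^{6+q}$ with $\nabla^kR=0$ for some $k$.
\end{itemize}
\end{itemize}
\end{theo}
\proof
Let $\cS_a$ be the ordinary system with unknowns $n_j,z_j$, $1\le j\le m$, with equations
\begin{equation}\label{euler}
n_j'=0,\qquad P(a,n)=0,\qquad\tau z_j'=n_jz_j,
\end{equation}
and with tests $1$ and $(\tau-1)z_1\cdots z_m$. By Theorem \ref{univ}\,(c) the algebras $\fh_a=\fh(\cS_a)$ form a polynomial family.

If $n$ is a real zero of $P(a,\cdot)$, then $z_j=\tau^{n_j}$ gives an analytic solution on $(0,\infty)$. The tests are independent, since the second one vanishes at $\tau=1$ but not identically. If $n\in\NN_0^m$, then the same formula gives a polynomial solution on $\RR$. By Theorem \ref{univ}\,(a) condition (i) implies the other conditions, both in (A) and in (B).

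Conversely, let $M$ have holonomy algebra $\fh_a$. Passing to the universal cover we may assume that $M$ is simply connected. Theorem \ref{univ}\,(b) provides a solution $(n,z)$ on $(M,\tau)$. The vector $n$ is constant, and it is a zero of $P(a,\cdot)$. This proves (A).

Since the second test is not identically zero, there is a point at which no $z_j$ vanishes. Let $M$ be complete, and let $c:\RR\to M$ be a geodesic through this point with $d\tau(\dot c)\ne0$. As $d\tau$ is parallel, $\tau\circ c$ is an affine bijection of $\RR$. Taking it as the parameter we obtain from $z_j\circ c$ a non-zero smooth solution of $\tau z'=n_jz$ on all of $\RR$. If instead $\nabla^kR=0$, then $z_j$ is a non-zero polynomial in $\tau$, and we obtain such a solution as well. On one of the two open half-lines this solution equals $C|\tau|^{n_j}$ with $C\ne0$. All its derivatives are bounded near $0$, which forces $n_j\in\NN_0$. This proves (B).
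\qed

The polynomial $P=a-n_1$ already gives a line of holonomy algebras $\fh_a$, $a\in\RR$, of which exactly those with $a\in\NN_0$ belong to complete manifolds.

\subsection{Smooth metrics}

For metrics which are not analytic one can force integrality without using completeness. The use of the sine function for such a purpose goes back to Richardson \cite{R68} and Adler \cite{A69}.

\begin{pr}\label{smooth}
For $P$ as in Theorem \ref{main} one can compute a polynomial family $\fh'_a\subset\so(6,q')$ such that $\fh'_a$ is the holonomy algebra of a smooth pseudo-Riemannian manifold if and only if $P(a,\cdot)$ has a zero in $\ZZ^m$. In that case the manifold can be chosen complete and Ricci-flat.
\end{pr}
\proof
We take real unknowns $n_1,\dots,n_m,c,e,\zeta,b_0,b_1$ and complex unknowns $z_0,\dots,z_m$, and we put $n_0=1$. The tests are $1,b_0,b_1$, and the equations are
\begin{gather*}
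n_j'=c'=0,\qquad P(a,n)=0,\qquad(c-3)(4-c)=e^2,\qquad z_j'=i\,c\,n_jz_j\zeta',\\
b_0\zeta=b_0(z_j-1)=0,\qquad b_1(\zeta-1)=b_1\,{\rm Im}\,z_j=0 .
\end{gather*}
For a solution on $(M,\tau)$ the functions $z_j\exp(-icn_j\zeta)$ are constant. At a point with $b_0\ne0$ we see that they equal $1$. At a point with $b_1\ne0$ we then get $\sin(cn_j)=0$ for all $j$. Since $n_0=1$ and $3\le c\le4$, the number $c$ is the smallest positive zero of the sine function. Hence $n\in\ZZ^m$.

Conversely, let $n$ be an integer zero and let $c$ be this number. Choose a smooth function $\zeta$ on $\RR$ which equals $0$ on one interval and $1$ on another, and bump functions $b_0,b_1$ supported in these intervals. With $z_j=\exp(icn_j\zeta)$ and a suitable constant $e$ this is a solution on $\RR$. Now apply Theorem \ref{univ}.
\qed

\subsection{Summary}

We use the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{M93}: for every recursively enumerable set $S\subset\NN_0$ there is an integer polynomial $P_0(a,n)$ such that a number $a\in\NN_0$ lies in $S$ if and only if $P_0(a,\cdot)$ has a zero in non-negative integers.

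\begin{theo}\label{summary}
\begin{itemize}
\item[{\rm (a)}] For a polynomial family $\fh_a$, the set of parameters $a$ for which $\fh_a$ is the holonomy algebra of an analytic metric is semi-algebraic over $\QQ$. Every semi-algebraic set over $\QQ$ arises in this way in index $6$.
\item[{\rm (b)}] Let $S\subset\NN_0$ be recursively enumerable. There is a polynomial family $\fh_a\subset\so(6,q)$, $a\in\RR$, of holonomy algebras of analytic Ricci-flat metrics such that $\fh_a$ is the holonomy algebra of a complete manifold if and only if $a\in S$.
\item[{\rm (c)}] There is a number $q_0$ with the following property. Fix $p\ge6$, $q\ge q_0$ and one of the following classes of pseudo-Riemannian manifolds:
\begin{itemize}
\item complete manifolds,
\item complete analytic manifolds,
\item manifolds with $\nabla^kR=0$ for some $k$,
\item all smooth manifolds.
\end{itemize}
Then no algorithm decides whether a subalgebra of $\so(p,q)$, given by a basis of rational matrices, is the holonomy algebra of a manifold in this class. The same holds if the manifolds are required to be Ricci-flat.
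\end{itemize}
\end{theo}
\proof
The first part of (a) follows from Theorem \ref{analytic}. Every semi-algebraic set over $\QQ$ is the projection of the real zero set of one integer polynomial, so the second part follows from Theorem \ref{main}\,(A).

For (b) we apply Theorem \ref{main} to
$$P(a,n_0,n)=(2n_0-1)\big((a-n_0)^2+P_0(a,n)^2\big).$$
This polynomial has a real zero for every $a$, and it has a zero in non-negative integers exactly for $a\in S$.

For (c) we choose a set $S$ which is recursively enumerable but not recursive. An algorithm for one of the first three classes, applied to the family in (b), would decide membership in $S$ by Theorem \ref{main}\,(B). For the last class we replace each variable $n_j$ in $P$ by a sum of four squares and use Proposition \ref{smooth}. To pass to a larger signature we let the algebras act trivially on an additional summand. The metrics are then multiplied by a flat factor, and Theorem \ref{univ}\,(b) still applies.
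\qed

For each fixed $k$ the holonomy algebras of analytic metrics with $\nabla^kR=0$ can be recognised by an algorithm (Remark \ref{fixedk}). The case $k=1$ is that of symmetric spaces. It follows that in the family of Theorem \ref{summary}\,(b), with $S$ not recursive, the smallest possible order $k$ is not bounded by any computable function of $a\in S$. We have made no attempt to minimise $q_0$, and we do not claim that $6$ is the smallest index in which these phenomena occur. The method says nothing about the existence of compact manifolds with a given holonomy algebra.

\end{document}
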